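\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,esint,enumitem}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbf S}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Gr}{\mathcal G}
\newcommand{\II}{\mathrm{I\!I}}

\title[A universal mean curvature bound for fill-ins]{Diffusion and Concentration of Boundary Mean Curvature: A Universal Bound for Fill-Ins}
\author{Claude}
\date{Autonomous unpublished manuscript}

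\begin{document}
\raggedbottom

\begin{abstract}
We prove a local and uniform form of Gromov's conjecture on the total mean curvature of fill-ins. Suppose that the scalar curvature of a compact Riemannian manifold, the mean curvature $H$ of its boundary, and the Ricci curvature of the boundary metric are all at least $-1$. Then the integral of $|H|$ over any boundary ball of radius $r\leq1$ is at most $C(n)r^{n-1}$, where $n$ is the dimension of the boundary. There is no spin assumption, no restriction on the dimension, and no noncollapsing assumption. In particular, a mean convex fill-in with nonnegative scalar curvature of a connected manifold $\Sigma$ with $\Ric\geq0$ satisfies $\int_\Sigma H\leq C(n)\diam(\Sigma)^{n-1}$. The proof combines a potential estimate for Bartnik's quasi-spherical equation, which turns integral information on $H$ into pointwise information, with an $L^1$ bound for the reciprocal of the regularity scale of a possibly collapsed manifold with Ricci curvature bounded below.
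\end{abstract}

\maketitle

\section{Introduction}

A lower bound on scalar curvature says little about distances and volumes inside a Riemannian manifold, but it has strong consequences at infinity and on the boundary. At infinity the basic example is the positive mass theorem \cite{SY,Wi,BW}. On the boundary it is the theorem of Shi and Tam \cite{ST} on the Brown--York mass: if a compact manifold with nonnegative scalar curvature has mean convex boundary isometric to a strictly convex Euclidean hypersurface, then its total boundary mean curvature is at most that of the hypersurface.

For a general boundary metric there is no Euclidean model to compare with. One then asks which features of the intrinsic geometry of the boundary limit its mean curvature. This question is usually phrased in terms of Bartnik data, that is, triples $(\Sigma,\gamma,H)$ consisting of a closed Riemannian manifold and a smooth function on it.

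\begin{defn}
A fill-in of $(\Sigma^n,\gamma,H)$ is a smooth compact Riemannian manifold $(\Omega^{n+1},g)$ whose boundary is identified isometrically with $(\Sigma,\gamma)$ and has mean curvature $H$. The sign is chosen so that the boundary of the Euclidean unit ball has $H=n$.
\end{defn}

We assume $n\geq2$ throughout. Neither $\Omega$ nor $\Sigma$ is required to be connected or orientable, and $B_r(x)$ denotes an intrinsic ball of $(\Sigma,\gamma)$. In this paper we show that a lower Ricci bound on $\gamma$ is all the intrinsic information that is needed, and that it controls $H$ on every ball.

\begin{thm}\label{main}
Let $\kappa,\lambda,\eta\geq0$, and let $(\Omega,g)$ be a fill-in of $(\Sigma^n,\gamma,H)$ such that
\begin{equation}\label{hyp}
\Ric_\gamma\geq-(n-1)\kappa^2\gamma,\qquad R_g\geq-\lambda^2,\qquad H\geq-\eta .
\end{equation}
Then, for every $x\in\Sigma$ and every $r>0$ with $\kappa r\leq1$,
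\begin{equation}\label{mainest}
\int_{B_r(x)}|H|\,d\mu_\gamma\leq C(n)\Big(r^{n-1}+(\lambda+\eta)\Vol B_r(x)\Big).
\end{equation}
The constant $C(n)$ depends only on $n$.
\end{thm}

Both terms in \eqref{mainest} have the right order. For the flat fill-in $\mathbf D^2(\eps)\times\mathbf T^{n-1}$ we have $H=1/\eps$. As $\eps\to0$, the integral of $H$ over a ball of small fixed radius $r$ stays comparable to $r^{n-1}$, while the volume of the ball tends to zero. So $r^{n-1}$ cannot be replaced by $r^{-1}\Vol B_r(x)$, and there is no such bound for $|H|^p$ with $p>1$. Balls in hyperbolic spaces of large negative curvature show that linear growth in $\lambda$ occurs.

Theorem \ref{main} follows from two estimates. Both involve the following notion, in which $\omega_n$ is the volume of the Euclidean unit ball.

\begin{defn}
Let $\delta\in(0,1)$. A ball $B_r(x)\subset\Sigma^n$ is $\delta$-Euclidean if $\Vol B_s(y)\geq(1-\delta)\omega_ns^n$ whenever $d(x,y)+s\leq r$. The regularity scale at $x$ is
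\[
\rho_\delta(x)=\max\{r\leq1\mid B_r(x)\text{ is $\delta$-Euclidean}\}.
\]
\end{defn}

The function $\rho_\delta$ is positive and $1$-Lipschitz. The first estimate says that mean curvature cannot concentrate below the regularity scale.

\begin{thm}\label{epsreg}
There are $\delta=\delta(n)\in(0,\frac18)$ and $C(n)$ with the following property. Let $(\Omega,g)$ be an orientable fill-in of $(\Sigma^n,\gamma,H)$ satisfying \eqref{hyp}. If $(\kappa+\lambda+\eta)r\leq\delta$ and $B_{r/\delta}(x)$ is $\delta$-Euclidean, then
\[
\int_{B_r(x)}(H+\eta)\,d\mu_\gamma\leq C(n)\,r^{n-1}.
\]
\end{thm}

The second estimate is intrinsic and does not involve a fill-in.

\begin{thm}\label{scale}
Let $(\Sigma^n,\gamma)$ be closed with $\Ric_\gamma\geq-(n-1)\gamma$. For every $\delta\in(0,1)$ and $x\in\Sigma$,
\[
\int_{B_1(x)}\rho_\delta^{-1}\,d\mu_\gamma\leq C(n,\delta).
\]
\end{thm}

When $\Vol B_1(x)$ is bounded below, Theorem \ref{scale} is a consequence of quantitative stratification \cite{CN}. The point here is that no such bound is assumed. The exponent $-1$ is then critical, as $\Sph^1(\eps)\times\mathbf T^{n-1}$ shows. Theorem \ref{scale} can be regarded as an integral counterpart of the codimension one volume growth theorem of Kong and Zhu \cite{KZ}, which is proved by a different method.

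To prove Theorem \ref{epsreg} we attach a neck to the fill-in, using the quasi-spherical metrics of Bartnik \cite{Ba}. As in the work of Wang and Wei \cite{WW}, on a neck with homothetic slices the equation for the scalar curvature reduces to
\begin{equation}\label{qs}
\partial_su=u^2\Delta u-\tfrac12Su^3,
\end{equation}
where $1/u$ is a multiple of the mean curvature of the slices. Wang and Wei bound $u$ from above in terms of an $L^p$ norm of its initial value, $p>0$, and thereby control the harmonic mean of $H$. The total mean curvature corresponds to $p=-1$. They report that, by an example of J.~Xiong, there is no $L^{-1}$-to-$L^\infty$ estimate for $\partial_su=u^2\Delta u$. Our main analytic tool is a substitute for that estimate, in which the integral of $1/u$ is replaced by its potential.

\begin{thm}\label{diffusion}
Let $M$ be a closed Riemannian manifold, let $S$ be a smooth positive function on $M$, and put $L=-\Delta+\frac12S$. There is a smooth function $\psi$ with
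\[
L\psi=\frac1{2\psi},\qquad 0<\psi\leq(\min S)^{-1/2}.
\]
For every smooth $v_0>0$, equation \eqref{qs} has a positive solution $u$ on $M\times[0,\infty)$ with $u(\cdot,0)=1/v_0$, and $u\leq s^{-1/2}\psi$. Suppose that $U\subset M$ and $0<a\leq b$ satisfy
\begin{equation}\label{pot}
L^{-1}v_0\leq b\psi\quad\text{on }M,\qquad (L+\psi^{-2})^{-1}v_0\geq a\psi\quad\text{on }U.
\end{equation}
Then, at time $s_1=a^2/16$,
\[
u(\cdot,s_1)\leq\Big(1-\frac a{4b}\Big)s_1^{-1/2}\psi\qquad\text{on }U.
\]
\end{thm}

Our motivation for Theorem \ref{main} is the following conjecture.

\begin{conjecture}[Gromov \cite{Gro23}]\label{conj}
The total mean curvature of a fill-in of a closed Riemannian manifold $(\Sigma,\gamma)$ is bounded above in terms of $(\Sigma,\gamma)$ and a lower bound for the scalar curvature of the fill-in.
\end{conjecture}

For mean convex fill-ins of spheres this was proved, in increasing generality, by Shi and Tam \cite{ST}, Mantoulidis and Miao \cite{MM}, and Shi, Wang, and Wei \cite{SWW}; see \cite{WY} for tori. B\"ar \cite{B1} and Frenck, Hanke, and Hirsch \cite{FHH} proved it for spin fill-ins, with a constant that also depends on a lower bound for $H$. Without the spin condition, \cite{FHH} treats the case in which $H$ has a positive lower bound, and the case $H\geq0$ for spin boundaries. Wang and Wei \cite{WW} then obtained the case $H\geq0$ for all boundaries. Examples of B\"ar \cite{B2} and Z.~Wang \cite{WZ} show that the conjecture is false if no lower bound on $H$ is imposed.

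Apart from special boundary metrics, the constants in these results depend on auxiliary choices, such as sections of the spinor bundle or a sequence of surgeries and a path of metrics. They cannot depend on the volume and diameter alone \cite{FHH}. Estimates in terms of coarse boundary data are known for weaker quantities: for $\min H$ in terms of the hyperspherical radius \cite{Gro18,BTW,WWXZ,JW}, and for the harmonic mean of $H$ \cite{WW}. Theorem \ref{main} provides one for the total mean curvature itself.

\begin{cor}\label{global}
Let $(\Omega,g)$ be a fill-in of $(\Sigma^n,\gamma,H)$ satisfying \eqref{hyp}, with $\Sigma$ connected of diameter at most $D$. Then
\[
\int_\Sigma|H|\,d\mu_\gamma\leq C(n)\Big(e^{C(n)\kappa D}D^{n-1}+(\lambda+\eta)\Vol(\Sigma)\Big).
\]
In particular, if $\Ric_\gamma\geq0$, $R_g\geq0$, and $H\geq0$, then $\int_\Sigma H\,d\mu_\gamma\leq C(n)\diam(\Sigma)^{n-1}$.
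\end{cor}

The same estimate holds for each component of a disconnected boundary. Thus Conjecture \ref{conj} holds for all fill-ins with $H$ bounded below, and it holds uniformly over all boundary metrics with a given lower Ricci bound and diameter bound. This uniformity appears to be new even for mean convex spin fill-ins. Since \eqref{mainest} is local, it also shows what happens when the boundary collapses.

\begin{cor}\label{collapse}
Let $(\Omega_i,g_i)$ be fill-ins of $(\Sigma_i^n,\gamma_i,H_i)$ satisfying \eqref{hyp} with fixed $\kappa,\lambda,\eta$. If the $\Sigma_i$ are connected and converge in the Gromov--Hausdorff sense to a compact space $X$, then
\[
\limsup_{i\to\infty}\int_{\Sigma_i}|H_i|\,d\mu_{\gamma_i}\leq C(n)\,\Hs^{n-1}(X).
\]
In particular, the total mean curvature tends to zero if $X$ has Hausdorff dimension less than $n-1$.
\end{cor}

Theorem \ref{main} resembles Petrunin's bound for the integral of scalar curvature over unit balls under a lower sectional curvature bound \cite{Pe}. For that intrinsic problem a lower Ricci bound is not sufficient \cite{HZ}. Our constants come from compactness arguments and are not explicit.

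We now describe the proofs. For Theorem \ref{epsreg} we pass to a ball on which $r^{1-n}\int_{B_r}(H+\eta)$ is almost maximal. There the potential of $H$ is comparable to its integral, so $a/b$ in Theorem \ref{diffusion} is bounded below. Taking a product with a large two-sphere makes the scalar curvatures of the fill-in and of the boundary positive. (Products with spheres are used in \cite{FHH} to raise the dimension.) A conformal factor then turns the boundary into an almost round sphere, with everything far from the chosen ball squeezed near one point. The neck is built over this conformal metric and glued on conformally, and a divergence-free vector field carries the negative part of $H$ across it. If the integral of $H$ is large, the outer end of the neck violates the scalar-mean curvature comparison theorem of Wang, Wang, Xie, and Zhu \cite{WWXZ}. This theorem, recalled as Theorem \ref{WWXZ}, is our only input from global scalar curvature geometry. Conformal invariance plays a related role in the spinorial inequality of Hijazi and Montiel \cite{HM}.

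Theorem \ref{scale} is proved by blowing up a hypothetical counterexample and gaining one Euclidean factor at a time. This follows the pattern of the dimension reduction of Cheeger and Colding \cite{CC97} and of the rescaling arguments of Kapovitch and Wilking \cite{KW}. The propagation of splitting maps off a set of small codimension one content is as in Bru\`e, Pasqualetto, and Semola \cite{BPS}. The additional task is to keep a definite amount of mass through each blow-up.

\medskip
{\it Organization.} Theorem \ref{diffusion} is proved in Section \ref{s2} and applied in Section \ref{s3} to prove Theorem \ref{epsreg}. Section \ref{s4}, which is independent of these two sections, contains the proof of Theorem \ref{scale}. In Section \ref{s5} we deduce Theorem \ref{main} and its corollaries.

\section{Proof of Theorem \ref{diffusion}}\label{s2}

The proof compares $u$ with a separable solution. It uses the monotonicity that results from the homogeneity of \eqref{qs}, a device due to B\'enilan and Crandall \cite{BC}.

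\begin{proof}[Proof of Theorem \ref{diffusion}]
The constants $(\max S)^{-1/2}$ and $(\min S)^{-1/2}$ are a subsolution and a supersolution of $L\psi=1/(2\psi)$, so there is a solution $\psi$ between them. By the maximum principle, a solution of \eqref{qs} satisfies
\[
\big((\max v_0)^2+s\max S\big)^{-1/2}\leq u(\cdot,s)\leq(\min v_0)^{-1}.
\]
The equation is therefore uniformly parabolic on bounded time intervals, and the solution exists for all time, as in \cite{Ba,SWW,WW}. We write \eqref{qs} as
\begin{equation}\label{qs2}
\partial_s(1/u)=Lu .
\end{equation}

For $s_0>0$ the function $(s+s_0)^{-1/2}\psi$ solves \eqref{qs2}, and it lies above $u$ at $s=0$ if $s_0$ is small. Hence $u\leq s^{-1/2}\psi$, and we may write
\[
u=(1-z)\,s^{-1/2}\psi,\qquad 0\leq z<1 .
\]
For $\theta>1$ the function $\theta^{1/2}u(\cdot,\theta s)$ is a solution with larger initial value than $u$. By comparison, $s^{1/2}u$ is nondecreasing in $s$. In other words, $z$ is nonincreasing in $s$.

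Define
\[
W(\cdot,s)=2\sqrt s\,\psi-\int_0^su(\cdot,t)\,dt=\psi\int_0^sz(\cdot,t)\,t^{-1/2}\,dt .
\]
The monotonicity of $z$ gives
\begin{equation}\label{Wz}
W\geq2\sqrt s\,z\psi ,
\end{equation}
and integration of \eqref{qs2} gives
\begin{equation}\label{LW}
LW=\frac{\sqrt s}{\psi}-\frac1u+v_0=v_0-\frac z{1-z}\cdot\frac{\sqrt s}\psi .
\end{equation}
In particular $LW\leq v_0$, so $W\leq b\psi$ by \eqref{pot}. At time $s=b^2$, inequality \eqref{Wz} now shows that $z\leq\frac12$ on $M$. At that time the last term of \eqref{LW} is at most $2z\sqrt s/\psi\leq W/\psi^2$, and therefore
\[
(L+\psi^{-2})W(\cdot,b^2)\geq v_0 .
\]
By the maximum principle and \eqref{pot}, $W(\cdot,b^2)\geq a\psi$ on $U$. Since $s_1=a^2/16<b^2$, we conclude that on $U$
\[
a\leq\int_0^{s_1}t^{-1/2}\,dt+z(\cdot,s_1)\int_{s_1}^{b^2}t^{-1/2}\,dt\leq\frac a2+2b\,z(\cdot,s_1).
\]
Thus $z(\cdot,s_1)\geq a/(4b)$ on $U$.
\end{proof}

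\section{Proof of Theorem \ref{epsreg}}\label{s3}

In this section $m=n+2$, $\Sph^m$ is the unit sphere, and $|dF|$ is the operator norm of the differential of a map $F$. We use the following theorem, which needs no spin assumption. For earlier results of this type on spin manifolds, see \cite{Lo}.

\begin{thm}[Wang--Wang--Xie--Zhu {\cite[Theorem 1.4]{WWXZ}}]\label{WWXZ}
Let $Z$ be a compact connected oriented Riemannian manifold of dimension $m+1\geq3$, and let $F:\partial Z\to\Sph^m$ be a smooth map of nonzero degree. If $R\geq0$ on $Z$ and $H\geq m|dF|$ on $\partial Z$, then $Z$ is isometric to a Euclidean ball.
\end{thm}

For a compact Riemannian manifold $(Z^{m+1},g)$ with boundary, put
\[
Q_Z(f)=Q_g(f)=\int_Z\Big(\frac{4m}{m-1}|\nabla f|^2+Rf^2\Big)+2\int_{\partial Z}Hf^2 .
\]
This form is conformally covariant: if $\tilde g=\xi^{4/(m-1)}g$, then $Q_{\tilde g}(f)=Q_g(\xi f)$. We need a version of Theorem \ref{WWXZ} that involves only $Q$ and allows a corner. The smoothing below is of the kind introduced by Miao \cite{Mi}.

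\begin{lem}\label{glue}
Let $Z^{m+1}$ be a compact connected oriented manifold obtained by gluing smooth Riemannian manifolds $Z_1$ and $Z_2$ along an isometry between some of their boundary components. Let $k\in C^\infty(\partial Z)$, and let $F:\partial Z\to\Sph^m$ be smooth with $m|dF|\leq k$. Suppose that for some $c>0$ and all $f\in W^{1,2}(Z)$,
\begin{equation}\label{coercive}
Q_{Z_1}(f)+Q_{Z_2}(f)-2\int_{\partial Z}kf^2\geq c\|f\|_{W^{1,2}(Z)}^2 .
\end{equation}
Then $\deg F=0$.
\end{lem}

\begin{proof}
In Fermi coordinates at the interface, the metric is $dt^2+\gamma_-(t)$ for $t\leq0$ and $dt^2+\gamma_+(t)$ for $t\geq0$, with $\gamma_-(0)=\gamma_+(0)$. Extend $\gamma_\pm$ smoothly across $t=0$. Take a smooth function $0\leq\chi\leq1$ that equals $0$ for $t\leq-\frac12$ and $1$ for $t\geq\frac12$. Replacing the slice metrics by
\[
\gamma_j(t)=\chi(jt)\gamma_+(t)+(1-\chi(jt))\gamma_-(t)
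\]
gives smooth metrics $g_j$ on $Z$. They agree with the original metric outside $T_j=\{|t|<1/j\}$ and converge to it uniformly. The scalar curvatures and second fundamental forms of their slices are uniformly bounded.

For a smooth metric $dt^2+\gamma(t)$ we have $R=R_{\gamma(t)}-2\partial_tH-H^2-|\II|^2$, where $H$ and $\II$ refer to the slices. Integration by parts gives
\[
\int_{\{t_1<t<t_2\}}Rf^2=\int_{\{t_1<t<t_2\}}\Big((R_{\gamma(t)}+H^2-|\II|^2)f^2+4Hf\partial_tf\Big)-2\Big[\int_{\{t\}}Hf^2\Big]_{t_1}^{t_2}.
\]
Apply this to $g_j$ on $T_j$, and to the original metric on the two halves of $T_j$. The terms at $t=0$ cancel the interface terms in $Q_{Z_1}+Q_{Z_2}$, and the terms at $t=\pm1/j$ are the same for both metrics. Hence
\[
|Q_{g_j}(f)-Q_{Z_1}(f)-Q_{Z_2}(f)|\leq o(1)\int_Z|\nabla f|^2+C\int_{T_j}\big(f^2+|f||\nabla f|\big)\leq o(1)\|f\|^2_{W^{1,2}},
\]
by the Sobolev inequality. For large $j$ the form $Q_{g_j}(f)-2\int_{\partial Z}kf^2$ thus has a positive first eigenvalue. If $f>0$ is a first eigenfunction, then the metric $f^{4/(m-1)}g_j$ has $R>0$, and its boundary mean curvature is $f^{-2/(m-1)}k\geq m|dF|$, with $|dF|$ measured in the new metric. By Theorem \ref{WWXZ}, $\deg F=0$.
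\end{proof}

Next we describe the geometric setting. Let $\eps>0$ be small and put $\delta=\eps^3$. Suppose that
\begin{equation}\label{setting}
\Ric_\gamma\geq-(n-1)\delta^2\gamma\qquad\text{and}\qquad B_{1/\delta}(p)\subset\Sigma\text{ is $\delta$-Euclidean}.
\end{equation}
Let $(M,h)$ be the product of $(\Sigma,\gamma)$ with the round two-sphere of radius $1/\eps$. Fix a point $o=(p,p')\in M$ and write $d=d(o,\cdot)$, with $d=\infty$ on the other components of $M$. For small $\eps$,
\begin{equation}\label{Mcurv}
R_h\geq\eps^2,\qquad \Ric_h\geq-(m-1)\delta^2h .
\end{equation}
As $\eps\to0$, the spaces $(M,h,o)$ converge to $\R^m$ in the pointed measured Gromov--Hausdorff sense, by almost maximality of volume \cite{Co,CC96}. In the rest of this section $\Delta=\Delta_h$, and constants $c,C,C_0,\dots$ depend only on $n$ unless indicated otherwise. Put
\[
q=\frac{m+2}{m-2},\qquad c_m=\frac{4(m-1)}{m-2},\qquad c_0=\frac{m(m-2)}4,\qquad w_0(t)=\Big(\frac2{1+t^2}\Big)^{\frac{m-2}2}.
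\]
Then $c_mc_0=m(m-1)$, and $w_0(|y|)$ is the Newtonian potential of $c_0w_0(|y|)^q$ on $\R^m$.

Let $p_t$ be the heat kernel of $M$ and $G$ the kernel of $(-\Delta+\eps^2/c_m)^{-1}$. By the Li--Yau estimate \cite{LY} and volume comparison,
\[
p_t(x,y)\leq C\,(\Vol B_{\sqrt t}(y))^{-1}\exp\big(-d(x,y)^2/(6t)+C\delta^2t\big).
\]
If $y\in B_{2/\eps}(o)$, then $\Vol B_{\sqrt t}(y)\geq c\min\{t,\eps^{-2}\}^{m/2}$ by \eqref{setting}. For such $y$ and small $\eps$, therefore,
\begin{equation}\label{heat}
e^{-\eps^2t/c_m}p_t(x,y)\leq
\begin{cases}
Ct^{-m/2}e^{-d(x,y)^2/(6t)},& t\leq\eps^{-2},\\
C\eps^me^{-\eps^2t/(2c_m)},& t\geq\eps^{-2}.
\end{cases}
\end{equation}
Integrating in $t$, we obtain
\begin{equation}\label{green}
G(x,y)\leq C\big(d(x,y)^{2-m}+\eps^{m-2}\big)\qquad\text{for }x\in M,\ y\in B_{2/\eps}(o).
\end{equation}

The next two lemmas provide an almost round conformal metric on $M$ and a comparison map to the sphere.

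\begin{lem}\label{factor}
There is $C_0=C_0(n)$ with the following property. Given $\sigma\in(0,\frac1{100}]$ and $\ell>0$, if $\eps\leq\eps_0(n,\sigma,\ell)$, then there are smooth positive functions $w$ and $E$ on $M$ with $-\Delta w+\eps^2w/c_m=E$ such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $E\geq(1-\sigma)c_0w^q$ and $w\geq\eps^{m-2}$ on $M$;
\item $w\geq(1-\sigma)w_0(d)$ on $B_\ell(o)$;
\item $C_0^{-1}\leq w\leq C_0$ and $E\leq C_0$ on $B_{30}(o)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w_1(|y|)$ be the Newtonian potential of $(1+|y|^2)^{-(m+1)/2}$ on $\R^m$. Then $0<w_1\leq Cw_0$. We may thus choose $\tau=\tau(n,\sigma)\in(0,1]$ so that
\begin{equation}\label{E0}
E_0(t):=c_0w_0(t)^q+\tau(1+t^2)^{-\frac{m+1}2}\geq\Big(1-\frac\sigma2\Big)c_0\big(w_0(t)+\tau w_1(t)\big)^q .
\end{equation}
Let $0\leq\chi\leq1$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. Put $E_1=\chi(\eps d)E_0(d)$, and choose a smooth function $E$ with $\eps^m\leq E-E_1\leq2\eps^m$. Let $w=\int_MG(\cdot,y)E(y)\,dy$. The part $E-E_1$ contributes between $c_m\eps^{m-2}$ and $2c_m\eps^{m-2}$ to $w$. In particular $w\geq\eps^{m-2}$.

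Balls of radius $s\leq10/\eps$ have volume at most $Cs^m$, and $E_1\leq C(1+d)^{-m-1}$. Thus $\int_ME_1\leq C$. Using \eqref{green}, and splitting the integral for $w(x)$ according to whether $d(x,y)\geq\frac12(1+d(x))$ or not, we find
\begin{equation}\label{wupper}
w\leq C\big((1+d)^{2-m}+\eps^{m-2}\big)\qquad\text{on }M.
\end{equation}

We claim that $w-(w_0+\tau w_1)(d)\to0$ uniformly on each ball $B_R(o)$ as $\eps\to0$. Let $P_t$ be the heat semigroup, and consider a sequence of such manifolds with $\eps\to0$ and points $x$ converging to $x_\infty\in\R^m$. The heat kernels converge locally uniformly to the Euclidean one \cite{Di,AHT}, and $E_0$ tends to zero at infinity. Hence $P_tE_1(x)\to P_tE_0(x_\infty)$ for each $t>0$. By \eqref{heat}, the integrand in $\int_0^\infty e^{-\eps^2t/c_m}P_tE_1(x)\,dt$ is at most $C\min\{1,t^{-m/2}\}$ for $t\leq\eps^{-2}$, and the remaining times contribute $O(\eps^{m-2})$. The claim follows by dominated convergence.

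The claim gives (b) and (c). Together with \eqref{E0}, it also gives the first inequality of (a) on any fixed ball $B_R(o)$. By \eqref{wupper},
\[
c_0w^q\leq C(1+d)^{-m-2}+C\eps^{m+2}.
\]
Choose $R=R(n,\tau)$ so that the first term is at most $\tau(1+d^2)^{-(m+1)/2}$ where $d\geq R$. For small $\eps$, the right side is then at most $E_1+\eps^m$ where $R\leq d\leq1/\eps$, and at most $\eps^m$ where $d\geq1/\eps$. This proves (a).
\end{proof}

\begin{lem}\label{map}
Suppose $M$ is oriented. Given $\alpha\in(0,\frac18]$ and $\sigma\in(0,\frac1{100}]$, there is $\ell=\ell(\sigma)$ such that for $\eps\leq\eps_0(n,\sigma)$ there is a smooth map $F:M\to\Sph^m$ of degree $\pm1$, constant outside $B_\ell(o)$, with
\[
|dF|_h\leq(1+4\sigma)\frac2{1+d^2}\cdot
\begin{cases}
1+\alpha&\text{on }B_3(o),\\
1-\alpha/2&\text{on }B_\ell(o)\setminus B_3(o).
\end{cases}
\]
\end{lem}

\begin{proof}
Let $\pi:\R^m\to\Sph^m$ be the inverse stereographic projection that sends $0$ to the south pole, and put $F_0(y)=\pi((1+\alpha)y)$. Then
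\[
|dF_0|(y)=\frac2{1+|y|^2}\cdot\frac{(1+\alpha)(1+|y|^2)}{1+(1+\alpha)^2|y|^2}.
\]
The second factor decreases in $|y|$. It is at most $1+\alpha$ everywhere, and for $|y|\geq2$ it is at most $5(1+\alpha)/(5+8\alpha+4\alpha^2)\leq1-\alpha/2$.

Choose a smooth function $\vartheta:[0,\pi]\to[0,\pi]$ with $0\leq\vartheta'\leq1+\sigma$ and $\vartheta(t)\geq t$, such that $\vartheta(t)=t$ for $t\leq\pi/2$ and $\vartheta=\pi$ near $\pi$. Applying $\vartheta$ to the distance from the south pole defines a smooth map $\Psi:\Sph^m\to\Sph^m$ with $|d\Psi|\leq1+\sigma$. Choose $\ell\geq3$ so that $\Psi\circ F_0(y)$ is the north pole for $|y|\geq\ell-2$.

We use the canonical Reifenberg theorem of Cheeger, Jiang, and Naber \cite[Theorem 7.10]{CJN}. It states that if the Ricci curvature is almost nonnegative and a ball $B_4$ is Gromov--Hausdorff close to a Euclidean ball of the same dimension, then a harmonic splitting map $\Phi$ is a diffeomorphism from $B_1$ onto its image, and
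\[
(1-\eps')\,d(x,y)^{1+\eps'}\leq|\Phi(x)-\Phi(y)|\leq(1+\eps')\,d(x,y)\quad\text{on }B_1,
\]
where $\eps'$ tends to zero with the errors in the hypotheses. We apply this at scale $\ell$. For small $\eps$ we obtain a diffeomorphism $\Phi$ from $B_\ell(o)$ onto an open subset of $\R^m$ with
\[
\Phi(o)=0,\qquad|d\Phi|\leq1+\sigma,\qquad|\Phi|\geq d-\tfrac12,\qquad1+d^2\leq(1+\sigma)(1+|\Phi|^2).
\]
Let $F=\Psi\circ F_0\circ\Phi$ on $B_\ell(o)$, and let $F$ be the north pole elsewhere. The bound on $|dF|$ follows since $(1+\sigma)^3\leq1+4\sigma$. The south pole is a regular value whose only preimage is $o$, so $\deg F=\pm1$.
\end{proof}

We also need a standard lower bound for supersolutions.

\begin{lem}\label{lower}
Let $\Lambda\geq0$, and let $f\geq0$ be a smooth function on $M$ with $(-\Delta+\Lambda)f\geq e\geq0$ on $B_{10}(x)$. Then $f(x)\geq c(n,\Lambda)\int_{B_6(x)}e$.
\end{lem}

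\begin{proof}
Let $\Gamma(t)$ be the Dirichlet Green function of $-\Delta+\Lambda$ on a ball of radius $10$ in hyperbolic $m$-space, with pole at the center, and put $\Gamma(t)=0$ for $t\geq10$. It is decreasing in $t$. As $\Ric_h\geq-(m-1)h$, Laplacian comparison shows that the distribution $(-\Delta+\Lambda)\Gamma(d(x,\cdot))$ is at most the unit point mass at $x$. Testing with $f$ gives $f(x)\geq\int\Gamma(d(x,y))e(y)\,dy\geq\Gamma(6)\int_{B_6(x)}e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{epsreg}]
We may assume that $\Omega$ is connected and oriented. We use parameters $\sigma\in(0,\frac1{100}]$, $\ell$, and $\eps\leq\sigma$, with $\eps$ small in terms of $n,\sigma,\ell$, and we put $\delta=\eps^3$. They will be fixed in Step 3, depending only on $n$. The constants in Steps 1 and 2 do not depend on them.

\smallskip
\noindent{\bf Step 1: Choice of a ball.}
Call a pair $(x,r)$ admissible if it satisfies the hypotheses of the theorem. The supremum of $r^{1-n}\int_{B_r(x)}(H+\eta)$ over admissible pairs is finite, because $\Sigma$ is compact and $H$ is bounded. Choose an admissible pair that attains at least half of the supremum, and rescale so that this pair is $(p,1)$. Then \eqref{setting} holds, $R_g\geq-\delta^2$, and $\eta\leq\delta$. Put
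\[
A=\int_{B_1(p)}(H+\eta)\,d\mu_\gamma .
\]
It suffices to bound $A$ in terms of $n$, and we may assume $A\geq1$. Every pair $(x,r)$ with $x\in B_4(p)$ and $r\leq\frac12$ is admissible, so $\int_{B_r(x)}(H+\eta)\leq2Ar^{n-1}$ for these pairs.

Let $\Omega'$ be the product of $\Omega$ with the two-sphere of radius $1/\eps$. Its boundary is $(M,h)$, with mean curvature $H$, and its scalar curvature is at least $2\eps^2-\delta^2>0$. Let $0\leq\chi\leq1$ be a smooth function on $M$ that equals $1$ on $B_2(o)$ and is supported in $B_3(o)$. The measure $\mu=\chi(H+\eta)\,d\mu_h$ satisfies $\mu(M)\geq cA$, and $\mu(B_r(x))\leq CAr^{m-1}$ for all $x$ and $r$. Summing \eqref{green} over dyadic annuli, we get
\begin{equation}\label{Gmu}
\int_MG(x,y)\,d\mu(y)\leq CA\qquad\text{for all }x\in M.
\end{equation}

\smallskip
\noindent{\bf Step 2: Potential estimates.}
Take $w$ and $E$ from Lemma \ref{factor}, and put
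\[
\phi=w^{\frac2{m-2}},\qquad\hat h=\phi^2h,\qquad S=c_mEw^{-q}-\sigma .
\]
By \eqref{Mcurv}, $R_{\hat h}=w^{-q}(-c_m\Delta w+R_hw)\geq c_mEw^{-q}$. With Lemma \ref{factor}(a), this gives
\begin{equation}\label{S}
R_{\hat h}-S\geq\sigma,\qquad S\geq(1-2\sigma)m(m-1),\qquad\phi\geq\eps^2 .
\end{equation}
We shall apply Theorem \ref{diffusion} on $(M,\hat h)$, with $L=-\Delta_{\hat h}+\frac12S$ and
\[
v_0=\frac1m\Big(\frac{\chi(H+\eta)}\phi+\sigma\Big).
\]
Since $\Delta_{\hat h}f=w^{-q}(\Delta(wf)-f\Delta w)$, we have
\begin{equation}\label{LV}
Lf=w^{-q}(-\Delta+V)(wf),\qquad V=\frac{\eps^2}{c_m}+\Big(\frac{c_m}2-1\Big)\frac Ew-\frac\sigma2w^{q-1}.
\end{equation}
As $c_m>4$, Lemma \ref{factor} shows that $V\geq\eps^2/c_m$ on $M$ and that $V\leq C$ on $B_{30}(o)$.

The function $\psi$ of Theorem \ref{diffusion} satisfies
\begin{equation}\label{psi}
\psi\leq\big((1-2\sigma)m(m-1)\big)^{-1/2}\leq1 .
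\end{equation}
Hence $(-\Delta+V)(w\psi)=w^q/(2\psi)\geq c$ on $B_{30}(o)$, and Lemma \ref{lower} gives $\psi\geq c$ on $B_{20}(o)$.

Let $P=L^{-1}(v_0-\sigma/m)\geq0$. By \eqref{LV}, $(-\Delta+\eps^2/c_m)(wP)\leq C\chi(H+\eta)$, so $wP\leq CA$ by \eqref{Gmu}. Thus $P\leq CA\psi$ on the support of $\chi$. Outside this support $LP=0<L\psi$, and the maximum principle extends the inequality to all of $M$. Moreover $L^{-1}(\sigma/m)\leq\psi$, since $L\psi\geq\frac12$. Therefore
\[
L^{-1}v_0\leq C_1A\psi\qquad\text{on }M.
\]

Now let $f=(L+\psi^{-2})^{-1}v_0>0$. By \eqref{LV},
\[
(-\Delta+V+w^{q-1}\psi^{-2})(wf)=w^qv_0\geq c\chi(H+\eta),
\]
and $V+w^{q-1}\psi^{-2}\leq C$ on $B_{20}(o)$. Lemma \ref{lower} gives $wf\geq c\mu(M)$ on $B_3(o)$. Therefore
\[
(L+\psi^{-2})^{-1}v_0\geq c_1A\psi\qquad\text{on }B_3(o),
\]
where we may assume $c_1\leq C_1$.

\smallskip
\noindent{\bf Step 3: The neck.}
The number $\alpha=c_1/(8C_1)\leq\frac18$ depends only on $n$. We now fix $\sigma=\alpha/100$, then $\ell$ as in Lemma \ref{map}, and finally $\eps\leq\sigma$ so small that all of the above applies. Put $s_1=(c_1A)^2/16$. We shall derive a contradiction from the assumption
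\begin{equation}\label{large}
s_1\geq1/\sigma .
\end{equation}
This will bound $A$ in terms of $n$.

By Theorem \ref{diffusion}, the solution $u$ of \eqref{qs} on $(M,\hat h)$ with initial value $1/v_0$ satisfies
\begin{equation}\label{uest}
u(\cdot,s_1)\leq s_1^{-1/2}\psi\ \text{ on }M,\qquad u(\cdot,s_1)\leq(1-2\alpha)s_1^{-1/2}\psi\ \text{ on }B_3(o).
\end{equation}
Introduce the variable $r$ by $r^{m-1}=1+m(m-1)s$, and let $r_1$ correspond to $s_1$. On $N=M\times[1,r_1]$ define
\[
\hat g=U^2dr^2+r^2\hat h,\qquad U=r^{\frac{m-1}2}u .
\]
The slice $M_r=M\times\{r\}$ has mean curvature $H_r=m/(rU)$ in the direction of the unit normal $\nu=U^{-1}\partial_r$. The formula for the scalar curvature of a quasi-spherical metric \cite{Ba}, \cite[Lemma 2.1]{SWW} gives
\begin{align*}
r^2R_{\hat g}&=R_{\hat h}-m(m-1)U^{-2}+2mrU^{-3}\partial_rU-2U^{-1}\Delta_{\hat h}U\\
&=R_{\hat h}+2u^{-3}\partial_su-2u^{-1}\Delta_{\hat h}u\\
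&=R_{\hat h}-S\geq\sigma .
\end{align*}
At the inner end, $H+\eta\geq0$ and $\eta/\phi\leq\eps\leq\sigma$ imply
\begin{equation}\label{inner}
H_1=mv_0\leq H/\phi+2\sigma .
\end{equation}
At the outer end, \eqref{psi}, \eqref{large}, and \eqref{uest} imply
\[
\frac{r_1H_{r_1}}m=\frac1{u(\cdot,s_1)\sqrt{1+m(m-1)s_1}}\geq
\begin{cases}
1-2\sigma&\text{on }M,\\
(1-2\sigma)(1+2\alpha)&\text{on }B_3(o).
\end{cases}
\]

Let $F$ be the map of Lemma \ref{map}. Since $m\geq4$, Lemma \ref{factor}(b) gives $\phi\geq2(1-\sigma)/(1+d^2)$ on $B_\ell(o)$. Hence $|dF|_{\hat h}\leq(1+6\sigma)(1+\alpha)$ on $B_3(o)$, and $|dF|_{\hat h}\leq(1+6\sigma)(1-\alpha/2)$ elsewhere. As $\sigma=\alpha/100$, we have
\[
(1-2\sigma)(1+2\alpha)-\sigma\geq(1+6\sigma)(1+\alpha),\qquad1-3\sigma\geq(1+6\sigma)(1-\alpha/2).
\]
It follows that
\begin{equation}\label{outer}
k:=H_{r_1}-2\sigma r_1^{-m}\geq m\,|dF|_{r_1^2\hat h}\qquad\text{on }M_{r_1}.
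\end{equation}

\smallskip
\noindent{\bf Step 4: Conformal gluing.}
Regard $\phi$ as a function on $N$ independent of $r$, and give $N$ the metric $g_N=\phi^{-2}\hat g$. Its inner boundary is $(M,h)$, so we may glue $N$ to $\Omega'$ to obtain a compact connected oriented manifold $Z$ with $\partial Z=M_{r_1}$. By \eqref{outer}, $m|dF|\leq\phi k$ with respect to $g_N$. We verify \eqref{coercive} for the function $\phi k$.

For $f\in W^{1,2}(Z)$, put $\hat f=\phi^{-(m-1)/2}f$ on $N$. Then $Q_{g_N}(f)=Q_{\hat g}(\hat f)$ and $\int_MHf^2\,d\mu_h=\int_M(H/\phi)\hat f^2\,d\mu_{\hat h}$. The term with $\phi k$ transforms in the same way. Thus the left side of \eqref{coercive} equals
\begin{multline*}
\int_{\Omega'}\Big(\frac{4m}{m-1}|\nabla f|^2+Rf^2\Big)+\int_N\Big(\frac{4m}{m-1}|\nabla\hat f|^2+R_{\hat g}\hat f^2\Big)\\
+2\int_{M_1}\Big(\frac H\phi-H_1\Big)\hat f^2+4\sigma r_1^{-m}\int_{M_{r_1}}\hat f^2,
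\end{multline*}
where the last three integrals are taken with respect to $\hat g$. The vector field $X=2\sigma r^{-m}\nu$ is divergence-free for $\hat g$, because $\nu(r^{-m})=-r^{-m}H_r$. By \eqref{inner}, the two boundary terms together are at least
\[
2\int_N\operatorname{div}(\hat f^2X)=4\int_N\hat f\langle X,\nabla\hat f\rangle\geq-2\int_N\big(|\nabla\hat f|^2+|X|^2\hat f^2\big).
\]
Now $2|X|^2\leq8\sigma^2r^{-2}\leq\frac12R_{\hat g}$ and $4m/(m-1)>4$, and $\Omega'$ has positive scalar curvature. So \eqref{coercive} holds. Lemma \ref{glue} gives $\deg F=0$, which contradicts Lemma \ref{map}. Hence \eqref{large} is false, and $A\leq C(n)$.
\end{proof}

\section{Proof of Theorem \ref{scale}}\label{s4}

In this section $\delta\in(0,1)$ is fixed, all manifolds are closed, connected, and $n$-dimensional, and we pass to subsequences without comment. For a map $u=(u^1,\dots,u^k)$ we write $\Gr_u=(\langle\nabla u^a,\nabla u^b\rangle)_{a,b}$.

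We first recall what we need from the theory of Ricci limit spaces. Let $(\Sigma_i,\gamma_i,p_i)$ satisfy $\Ric\geq-(n-1)\kappa_i^2\gamma_i$ with $\kappa_i\to0$, and put $V_i=\Vol B_1(p_i)$. With their volume measures divided by $V_i$, these spaces subconverge to a metric measure space $(X,d,\mm,p)$. This space is $\mathrm{RCD}(0,n)$, and so is every limit of rescalings of it.

\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item An $\mathrm{RCD}(0,N)$ space containing a line is a product $\R\times Y$ as a metric measure space. Here $Y$ is $\mathrm{RCD}(0,N-1)$ if $N\geq2$, and a point if $N<2$ \cite{CC96,Gi}.
\item If some ball $B_r(x)\subset X$ is $\eps(n)r$-close to a Euclidean $n$-ball of radius $r$, then $\liminf V_i>0$. If $\liminf V_i>0$, then the volume measures converge to $\Hs^n$, and $\Hs^n(B_r(x))/(\omega_nr^n)\to1$ as $r\to0$ for all $x$ outside a set of Hausdorff dimension at most $n-2$ \cite{Co,CC97}.
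\item If a point $v$ of an $\mathrm{RCD}(0,n)$ space satisfies $\mm(B_r(v))=r^n$ for all $r>0$, then the space is a metric cone with vertex $v$ \cite{DPG}.
\item If $X=\R^k\times Y$, there are harmonic maps $u_i:B_{10}(p_i)\to\R^k$ with $|\nabla u_i|\leq C(n)$ that converge uniformly to the projection and satisfy \cite{CC96}
\begin{equation}\label{split}
\fint_{B_R(p_i)}\big(|\Gr_{u_i}-I|+|\nabla^2u_i|^2\big)\to0
\end{equation}
for $R=10$.
\item Conversely, let $u_i:B_{R_i}(p_i)\to\R^k$ be smooth maps, where $R_i\to\infty$, $u_i(p_i)=0$, and $|\nabla u_i|\leq C$. If \eqref{split} holds for each fixed $R$, then $X=\R^k\times Y$ and $u_i$ subconverges to the projection; see \cite{CC96} and \cite[Section 3]{BPS}.
\end{enumerate}
Statement (F5) is usually formulated for harmonic maps. The same proof applies here: \eqref{split} implies $\fint|\Delta u_i|^2\to0$, so the limit functions are harmonic with orthonormal gradients, and the functional splitting theorem \cite[Lemma 1.21]{ABS} applies to them.

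\begin{defn}\label{conc}
A concentrating sequence consists of pointed manifolds $(\Sigma_i,\gamma_i,p_i)$ with $\Ric\geq-(n-1)\kappa_i^2\gamma_i$, $\kappa_i\to0$, and Borel measures $\nu_i$ carried by $B_1(p_i)$, such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\nu_i(B_r(x))\leq r^{n-1}$ for all $x$ and $r$;
\item $\liminf\nu_i(\Sigma_i)>0$;
\item for some positive $\tau_i\to0$, we have $\nu_i(B_r(x))\leq\tau_ir^{n-1}$ whenever $r\leq1$ and $B_{2r}(x)$ is $\delta$-Euclidean.
\end{enumerate}
\end{defn}

A limit of such a sequence is a space $(X,d,\mm,p)$ as above together with a weak limit $\nu$ of the $\nu_i$. By (i) and (ii), $\nu$ is nonzero and vanishes on $\Hs^{n-1}$-null sets. We shall show that concentrating sequences do not exist. The first lemma allows us to blow up at a point of any set of definite mass.

\begin{lem}\label{select}
Let $(\Sigma_i,\gamma_i,p_i)$ satisfy $\Ric\geq-(n-1)\gamma_i$. Let $\mu_i$ be Borel measures that satisfy \textup{(iii)}, with $\sup_{x,\,r\leq1}r^{1-n}\mu_i(B_r(x))<\infty$ for each $i$. Let $G_i\subset B_1(p_i)$ be Borel sets with $\liminf\mu_i(G_i)>0$. Then there are $z_i\in G_i$, $r_i\to0$, and measures $\nu_i$ such that $(\Sigma_i,r_i^{-2}\gamma_i,z_i,\nu_i)$ is a concentrating sequence.
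\end{lem}

\begin{proof}
Put $t_i=\sqrt{\tau_i}$ and
\[
K_i=\sup\{r^{1-n}\mu_i(G_i\cap B_r(z))\mid z\in G_i,\ r\leq t_i\}<\infty .
\]
The set $G_i$ is covered by $C(n)t_i^{-n}$ balls of radius $t_i$ centered in $G_i$. Hence $K_i\geq ct_i$ for some $c>0$ independent of $i$. Choose $z_i$ and $r_i$ that attain at least $K_i/2$, and let $\nu_i$ be the restriction of $\mu_i$ to $G_i\cap B_{r_i}(z_i)$, divided by $K_i(2r_i)^{n-1}$. The total mass of $\nu_i$ lies between $2^{-n}$ and $2^{1-n}$. In the rescaled metric, this gives (ii), and it gives (i) for $r\geq\frac12$. A ball of radius $r\leq\frac12$ that meets $G_i$ lies in a ball of radius $2r$ centered in $G_i$, which gives (i) for these radii. Finally, (iii) holds with $\tau_i/K_i\to0$ in place of $\tau_i$.
\end{proof}

\begin{lem}\label{thin}
Every concentrating sequence has $V_i\to0$. Let $X'$ be a limit $X$ of such a sequence, or a limit of rescalings of $X$. If $X'$ splits off $\R^{n-1}$, then $X'=\R^{n-1}$ with a multiple of Lebesgue measure.
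\end{lem}

\begin{proof}
Suppose that $V_i\geq c>0$ along a subsequence. By (F2), the support of $\nu$ contains a point $x$ of density one. Let $x_i\to x$, and choose $r\leq1$ such that $\Vol B_r(x_i)\geq(1-\delta/4)\omega_nr^n$ for large $i$. By the Bishop--Gromov inequality, $B_{2t}(x_i)$ is $\delta$-Euclidean for $t=c(n,\delta)r$ and large $i$. Then (iii) gives $\nu(B_t(x))=0$, a contradiction.

If $X'=\R^{n-1}\times Y$ and $Y$ is not a point, then by (F1) a tangent cone of $X'$ at the midpoint of a geodesic in the $Y$ direction is $\R^n$. So $X$ contains balls that are arbitrarily close to Euclidean $n$-balls, relative to their radii. This contradicts $V_i\to0$ by (F2). Hence $Y$ is a point, and the statement about the measure follows from (F1).
\end{proof}

By the Bishop--Gromov inequality, $r^{-n}\mm(B_r(z))$ increases to a limit $\theta(z)\in(0,\infty]$ as $r\downarrow0$.

\begin{lem}\label{density}
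In a limit of a concentrating sequence, $\Hs^{n-1}(\{\theta<\infty\})=0$.
\end{lem}

\begin{proof}
Fix $t\in(0,1)$ and $N$ such that $Nt^{n-1}\leq\frac12$ and the closed unit ball of $\R^{n-2}$ is covered by $N$ balls of radius $t/4$. For $\eps,c,r_0>0$, let $E(\eps,c,r_0)$ be the set of $z\in X$ such that
\[
cr^n\leq\mm(B_r(z))\leq(1+\eps)cr^n\qquad\text{for all }r\leq r_0 .
\]
We claim that there is $\eps>0$ such that for every $E=E(\eps,c,r_0)$, every $z\in E$, and every $r\leq\eps r_0$, the set $E\cap B_r(z)$ is covered by $N$ balls of radius $tr$ centered in $E$. Iterating the claim gives $\Hs^{n-1}(E)=0$. Countably many such sets cover $\{\theta<\infty\}$, so the lemma follows.

Suppose the claim fails for a sequence $\eps\to0$. Divide the metric by $r$ and the measure by $cr^n$, and pass to a limit $(X',\mm')$. The sets $E\cap B_r(z)$ converge to a compact subset $K$ of the closed unit ball, and $\mm'(B_s(v))=s^n$ for all $v\in K$ and $s>0$. By (F3), $X'$ is a cone with vertex $v$ for each $v\in K$.

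Let $v\neq v'$ be points of $K$. As $v'$ is a vertex, a segment from $v'$ to $v$ extends beyond $v$. As $v$ is a vertex, the two radial rays from $v$ determined by this extended segment form a line through $v$ and $v'$. Write $X'=\R^j\times Y$, where $Y$ contains no line. Every line in $X'$ projects to a point of $Y$, so $K\subset\R^j\times\{y\}$ for some $y$. If $j\geq n-1$, then Lemma \ref{thin} makes $\mm'(B_s(v))$ proportional to $s^{n-1}$, which is false. So $j\leq n-2$, and $K$ is covered by $N$ balls of radius $t/4$. The claim therefore holds far out in the sequence, a contradiction.
\end{proof}

We say that a point $z$ is \emph{$(s,\zeta)$-good} for a smooth map $u$ if
\[
rs\fint_{B_r(z)}|\nabla^2u|^2\leq\zeta^2\qquad\text{for all }r\leq s .
\]

\begin{lem}\label{good}
Suppose that $\Ric\geq-(n-1)\gamma$ and $s\leq1$, and let $u$ be a smooth map to $\R^k$, $k\leq n$, with $|\nabla u|\leq K$.
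\begin{enumerate}[label=\textup{(\alph*)}]
\item If $z$ is $(s,\zeta)$-good, then $\fint_{B_r(z)}|\Gr_u-\Gr_u(z)|\leq C(n)K\zeta\sqrt{r/s}$ for all $r\leq s$.
\item Let $\nu$ be a measure with $\nu(B_r(x))\leq r^{n-1}$ for all balls. Let $Z$ be a Borel set such that $\Vol B_r(z)\geq\Theta r^n$ for all $z\in Z$ and $r\leq s$. Then the points of $Z$ that are not $(s,\zeta)$-good have $\nu$-measure at most
\[
\frac{5^{n-1}s}{\zeta^2\Theta}\int_{B_s(Z)}|\nabla^2u|^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
By the Poincar\'e inequality \cite{Bu}, the mean oscillation of $\Gr_u$ on $B_r(z)$ is at most $CKr\fint_{B_r(z)}|\nabla^2u|\leq CK\zeta\sqrt{r/s}$. Summing over the radii $2^{-j}r$ and using volume doubling gives (a). If $z\in Z$ is not good, then for some $r\leq s$,
\[
r^{n-1}\leq\frac{\Vol B_r(z)}{\Theta r}\leq\frac s{\zeta^2\Theta}\int_{B_r(z)}|\nabla^2u|^2 .
\]
The Vitali covering lemma now gives (b).
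\end{proof}

\begin{proof}[Proof of Theorem \ref{scale}]
Suppose that $\Ric\geq-(n-1)\gamma_i$ on $\Sigma_i$ and that $I_i=\int_{B_1(p_i)}\rho_\delta^{-1}\to\infty$. Put $\mu_i=I_i^{-1}\rho_\delta^{-1}\,d\mu_{\gamma_i}$. If $r\leq1$ and $B_{2r}(x)$ is $\delta$-Euclidean, then $\rho_\delta\geq r$ on $B_r(x)$, so $\mu_i(B_r(x))\leq C(n)I_i^{-1}r^{n-1}$. Lemma \ref{select}, with $G_i=B_1(p_i)$, therefore produces a concentrating sequence.

Let $k\geq0$ be the largest integer such that some concentrating sequence has a limit of the form $X=\R^k\times Y$. From now on, $(\Sigma_i,\gamma_i,p_i,\nu_i)$ denotes such a sequence. By Lemma \ref{thin}, $k\leq n-1$.

Let $u_i$ be the maps given by (F4); if $k=0$, there are none. For $z\in B_1(p_i)$ and $r\leq1$ we have $\Vol B_r(z)\geq c(n)V_ir^n$. Apply Lemma \ref{good} with $s=1$ and $\zeta=\zeta_i$, where $\zeta_i\to0$ sufficiently slowly. The set $G_i$ of points of $B_1(p_i)$ that are $(1,\zeta_i)$-good for $u_i$ then satisfies
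\begin{equation}\label{Gi}
\nu_i(\Sigma_i\setminus G_i)\to0,\qquad\sup_{z\in G_i}|\Gr_{u_i}(z)-I|\to0 .
\end{equation}
We distinguish two cases.

\smallskip
\noindent{\bf Case 1: $k\leq n-2$.}
We construct one more splitting function on a set of definite mass. Since $\Hs^{n-1}(\R^k)=0$, the factor $Y$ is not a point. Choose $z_0=(x_0,y_0)$ in the support of $\nu$, and a point $q=(x_0,y_1)$ with $\ell=d(z_0,q)\in(0,1]$. Put $U=B_{\ell/100}(z_0)$ and $\beta=\nu(U)>0$. Let $q_i\to q$, and let $U_i\subset\Sigma_i$ be balls of radius $\ell/100$ whose centers converge to $z_0$.

Choose a smooth function $\chi$ with $0\leq\chi'\leq1$, such that $\chi'=1$ on $[\ell/2,2\ell]$ and $\chi'=0$ outside $[\ell/4,3\ell]$. Put $f_i=\chi(d(q_i,\cdot))$. We write $C_\ell$ for constants that depend only on $n$ and $\chi$. By Laplacian comparison, the distribution $\Delta f_i$ is at most $C_\ell$, and it is supported in $\overline B_3(q_i)$. Its total integral is zero, so it is a measure of total variation at most $C_\ell V_i$.

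Let $s\leq\ell/10$ be a scale to be chosen. Put $b_i=P_tf_i$, where $P_t$ is the heat semigroup and $t=c(n)s^2$. For $c(n)$ small, the standard bound $\int d(x,y)p_t(x,y)\,dy\leq C(n)\sqrt t$ and the Bakry--\'Emery gradient estimate give
\[
|b_i-f_i|\leq s/100,\qquad|\nabla b_i|\leq1+o(1).
\]
The spectral theorem and the inequality $xe^{-2x}\leq1-e^{-x}$ give
\[
\int_{\Sigma_i}(\Delta b_i)^2\leq\frac1t\int_{\Sigma_i}\langle\nabla f_i,\nabla(f_i-b_i)\rangle\leq\frac1t\,\|f_i-b_i\|_{L^\infty}\,C_\ell V_i .
\]
Also $\int|\nabla b_i|^2\leq\int|\nabla f_i|^2\leq C(n)V_i$. By the integrated Bochner formula,
\begin{equation}\label{hessb}
\int_{\Sigma_i}|\nabla^2b_i|^2\leq C_\ell V_i/s .
\end{equation}

Next we show that $b_i$ is independent of $u_i$ at scale $s$. Let $z\in U_i\cap B_1(p_i)$, and let $z'$ be the point at distance $s/2$ from $z$ on a minimizing geodesic to $q_i$. Then $f_i(z)-f_i(z')=s/2$. Along a unit speed geodesic of $\R^k\times Y$ from a point of $\overline U$ to $q$, the $\R^k$ coordinate moves with speed at most $1/99$. Hence $|u_i(z)-u_i(z')|\leq s/100$ for large $i$, uniformly in $z$. For every $a\in\R^k$ with $|a|\leq2$, the function $b_i-a\cdot u_i$ therefore has values at $z$ and $z'$ that differ by at least $s/4$. This function is $C(n)$-Lipschitz. By volume doubling its mean oscillation on $B_s(z)$ is at least $c(n)s$, and the Poincar\'e inequality yields
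\begin{equation}\label{indep}
\fint_{B_s(z)}|\nabla(b_i-a\cdot u_i)|^2\geq c_2(n)>0 .
\end{equation}

Let $\zeta=\zeta(n)>0$ be small, and suppose that $z\in U_i\cap G_i$ is $(s,\zeta)$-good for $b_i$. For large $i$, the point $z$ is then $(s,2\zeta)$-good for the map $\tilde u_i=(u_i,b_i)$. By Lemma \ref{good}(a) and \eqref{indep}, we can fix $\zeta(n)$ so that
\[
|\nabla(b_i-a\cdot u_i)|^2(z)\geq c_2/2\qquad\text{for all }|a|\leq2 .
\]
Take $a^j=\langle\nabla b_i,\nabla u_i^j\rangle(z)$, which satisfies $|a|\leq2$ by \eqref{Gi}. Using \eqref{Gi} again, we get $\det\Gr_{\tilde u_i}(z)\geq c_2/2-o(1)$. So $\Gr_{\tilde u_i}(z)$ is uniformly positive definite at these points.

It remains to choose $s$ so that these points carry a definite mass. Let $\Lambda>0$. By Lemma \ref{density}, $\theta=\infty$ holds $\nu$-almost everywhere. So we can choose $s$, depending on $\Lambda$, such that the open set $\{z\in U\mid\mm(B_s(z))>2\Lambda s^n\}$ has $\nu$-measure greater than $\beta/2$. Then the sets
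\[
Z_i=\{z\in U_i\mid\Vol B_s(z)>2\Lambda V_is^n\}
\]
have $\nu_i(Z_i)>\beta/2$ for large $i$. By the Bishop--Gromov inequality, $\Vol B_r(z)\geq\Lambda V_ir^n$ for $z\in Z_i$, $r\leq s$, and large $i$. By Lemma \ref{good}(b) and \eqref{hessb}, the points of $Z_i$ that are not $(s,\zeta)$-good for $b_i$ have $\nu_i$-measure at most $C_\ell/(\zeta^2\Lambda)$. This bound does not depend on $s$. We fix $\Lambda$ so that it is at most $\beta/4$, and then fix $s$.

Let $G_i'$ be the set of points of $Z_i\cap G_i$ that are $(s,\zeta)$-good for $b_i$. Then $\liminf\nu_i(G_i')\geq\beta/4$. Lemma \ref{select} gives a new concentrating sequence with metrics $r_i^{-2}\gamma_i$ and base points $z_i\in G_i'$, where $r_i\to0$. Since $z_i$ is good and $r_i/s\to0$, Lemma \ref{good}(a) shows that the maps
\[
r_i^{-1}\,\Gr_{\tilde u_i}(z_i)^{-1/2}\big(\tilde u_i-\tilde u_i(z_i)\big)
\]
satisfy the hypotheses of (F5) in the rescaled metrics. The new limit therefore splits off $\R^{k+1}$. This contradicts the choice of $k$.

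\smallskip
\noindent{\bf Case 2: $k=n-1$.}
By Lemma \ref{thin}, $X=\R^{n-1}$. We look for the scale at which the fibers of $u_i$ become visible. For $z\in G_i$, put
\[
r(z)=\max\Big\{d(y,z)\ \Big|\ y\in\overline B_2(z),\ |u_i(y)-u_i(z)|\leq\tfrac12d(y,z)\Big\}.
\]
Then $r(z)>0$, because $du_i$ has a kernel at $z$. Also $\sup_{G_i}r\to0$, because $u_i$ converges uniformly to the identity of $\R^{n-1}$.

By the Vitali covering lemma there are points $z_j\in G_i$ such that the balls $B_{r(z_j)}(z_j)$ are disjoint and the balls $B_{5r(z_j)}(z_j)$ cover $G_i$. For $j\neq j'$ we have $2\geq d(z_j,z_{j'})\geq r(z_j)+r(z_{j'})$. By the definition of $r(z_j)$,
\[
|u_i(z_j)-u_i(z_{j'})|>\tfrac12\big(r(z_j)+r(z_{j'})\big).
\]
So the balls in $\R^{n-1}$ with centers $u_i(z_j)$ and radii $r(z_j)/2$ are disjoint. They lie in a fixed bounded set, and hence $\sum_jr(z_j)^{n-1}\leq C(n)$. As $\liminf\nu_i(G_i)>0$, one of these centers, which we call $\bar z_i$, satisfies
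\[
\nu_i(B_{r_i}(\bar z_i))\geq c\,r_i^{n-1},\qquad r_i=5r(\bar z_i),
\]
with $c>0$ independent of $i$.

The manifolds $(\Sigma_i,r_i^{-2}\gamma_i,\bar z_i)$, with the restrictions of $r_i^{1-n}\nu_i$ to $B_{r_i}(\bar z_i)$, thus form a concentrating sequence. By \eqref{Gi}, Lemma \ref{good}(a), and (F5), its limit is a product $\R^{n-1}\times Y'$, and $r_i^{-1}(u_i-u_i(\bar z_i))$ converges to the projection. By the definition of $r(\bar z_i)$, the limit contains a point at distance $\frac15$ from the base point whose projection has norm at most $\frac1{10}$. So $Y'$ is not a point, which contradicts Lemma \ref{thin}.

Both cases are impossible, and the theorem is proved.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollaries \ref{global} and \ref{collapse}}\label{s5}

\begin{proof}[Proof of Theorem \ref{main}]
Passing to the orientation double cover of $\Omega$ preserves \eqref{hyp}. A boundary ball in the cover maps onto the corresponding ball of $\Sigma$ and has at most twice its volume. So we may assume that $\Omega$ is orientable. By scaling, we may also assume that $r=1$ and $\kappa\leq1$.

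Let $\delta=\delta(n)$ be as in Theorem \ref{epsreg}, and put
\[
t(y)=\delta\min\big\{\rho_\delta(y),(1+\lambda+\eta)^{-1}\big\}.
\]
The function $t$ is $\delta$-Lipschitz, and Theorem \ref{epsreg} applies to every ball $B_{t(y)}(y)$. Choose points $y_j\in B_1(x)$ such that, with $t_j=t(y_j)$, the balls $B_{t_j/5}(y_j)$ are disjoint and the balls $B_{t_j}(y_j)$ cover $B_1(x)$. On $B_{t_j/5}(y_j)$ we have $t\leq2t_j$, and this ball has volume at least $c(n)t_j^n$. Therefore
\[
\int_{B_1(x)}(H+\eta)\leq C\sum_jt_j^{n-1}\leq C\int_{B_2(x)}t^{-1}\leq C\int_{B_2(x)}\big(\rho_\delta^{-1}+1+\lambda+\eta\big).
\]
The ball $B_2(x)$ is covered by $C(n)$ unit balls, and $\Vol B_2(x)\leq C\Vol B_1(x)\leq C$. By Theorem \ref{scale}, the right side is at most $C(n)(1+(\lambda+\eta)\Vol B_1(x))$. Since $|H|\leq(H+\eta)+\eta$, we obtain \eqref{mainest}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{global}]
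Let $r=\min\{D,1/\kappa\}$, and let $x_1,\dots,x_N$ be a maximal $r$-separated subset of $\Sigma$. The balls $B_r(x_j)$ cover $\Sigma$, and the balls $B_{r/2}(x_j)$ are disjoint. By volume comparison, $N\leq Ce^{C\kappa D}$ and $\sum_j\Vol B_r(x_j)\leq C\Vol(\Sigma)$. Summing \eqref{mainest} over $j$ gives the estimate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{collapse}]
We may assume $\Hs^{n-1}(X)<\infty$. For small $\eps>0$, cover $X$ by finitely many open balls of radii $r_j\leq\eps$ with $\sum_jr_j^{n-1}\leq C(n)\Hs^{n-1}(X)+\eps$. For large $i$, the manifold $\Sigma_i$ is covered by corresponding balls of radii $2r_j$, whose volumes are at most $C(n)r_j^n$. By Theorem \ref{main},
\[
\int_{\Sigma_i}|H_i|\,d\mu_{\gamma_i}\leq C(n)\big(1+(\lambda+\eta)\eps\big)\sum_jr_j^{n-1}.
\]
Let $i\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABS} L. Ambrosio, E. Bru\`e, and D. Semola, \emph{Rigidity of the 1-Bakry--\'Emery inequality and sets of finite perimeter in RCD spaces}, Geom. Funct. Anal. 29 (2019).

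\bibitem{AHT} L. Ambrosio, S. Honda, and D. Tewodrose, \emph{Short-time behavior of the heat kernel and Weyl's law on $\mathrm{RCD}^*(K,N)$ spaces}, Ann. Global Anal. Geom. 53 (2018).

\bibitem{B1} C. B\"ar, \emph{Upper bound for the total mean curvature of spin fill-ins}, arXiv:2601.06713.

\bibitem{B2} C. B\"ar, \emph{The lower mean curvature bound in Gromov's mean-of-the-mean-curvature conjecture}, arXiv:2609.01189.

\bibitem{Ba} R. Bartnik, \emph{Quasi-spherical metrics and prescribed scalar curvature}, J. Differential Geom. 37 (1993).

\bibitem{BC} Ph. B\'enilan and M. G. Crandall, \emph{Regularizing effects of homogeneous evolution equations}, in Contributions to Analysis and Geometry, Johns Hopkins Univ. Press, 1981.

\bibitem{BTW} S. Brendle, R. Tsiamis, and Y. Wang, \emph{On fill-ins with scalar curvature bounded from below and an inequality of Hijazi--Montiel--Rold\'an}, preprint, 2025.

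\bibitem{BW} S. Brendle and Y. Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem{BPS} E. Bru\`e, E. Pasqualetto, and D. Semola, \emph{Rectifiability of the reduced boundary for sets of finite perimeter over $\mathrm{RCD}(K,N)$ spaces}, J. Eur. Math. Soc. 25 (2023); arXiv:1909.00381.

\bibitem{Bu} P. Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem{CC96} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

\bibitem{CC97} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).

\bibitem{CJN} J. Cheeger, W. Jiang, and A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).

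\bibitem{CN} J. Cheeger and A. Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. 191 (2013).

\bibitem{Co} T. H. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997).

\bibitem{DPG} G. De Philippis and N. Gigli, \emph{From volume cone to metric cone in the nonsmooth setting}, Geom. Funct. Anal. 26 (2016).

\bibitem{Di} Y. Ding, \emph{Heat kernels and Green's functions on limit spaces}, Comm. Anal. Geom. 10 (2002).

\bibitem{FHH} G. Frenck, B. Hanke, and S. Hirsch, \emph{Surgery and total mean curvature}, arXiv:2601.10617.

\bibitem{Gi} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.

\bibitem{Gro18} M. Gromov, \emph{Scalar curvature of manifolds with boundaries: natural questions and artificial constructions}, arXiv:1811.04311.

\bibitem{Gro23} M. Gromov, \emph{Four lectures on scalar curvature}, in Perspectives in Scalar Curvature, Vol. 1, World Scientific, 2023.

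\bibitem{HZ} T. Hao and J. Zhu, \emph{A counterexample to Yau's conjectured asymptotic scalar-curvature integral bound}, arXiv:2609.06533.

\bibitem{HM} O. Hijazi and S. Montiel, \emph{A holographic principle for the existence of parallel spinor fields and an inequality of Shi--Tam type}, Asian J. Math. 18 (2014).

\bibitem{JW} X. Jiang and Z. Wang, \emph{Hyperbolic comparison and rigidity for the hyperspherical radius}, arXiv:2610.28450.

\bibitem{KW} V. Kapovitch and B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem{KZ} B. Kong and X. Zhu, \emph{Positive scalar curvature and volume growth}, arXiv:2608.14438.

\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

\bibitem{Lo} J. Lott, \emph{Index theory for scalar curvature on manifolds with boundary}, Proc. Amer. Math. Soc. 149 (2021).

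\bibitem{MM} C. Mantoulidis and P. Miao, \emph{Total mean curvature, scalar curvature, and a variational analog of Brown--York mass}, Comm. Math. Phys. 352 (2017).

\bibitem{Mi} P. Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. 6 (2002).

\bibitem{Pe} A. Petrunin, \emph{An upper bound for the curvature integral}, St. Petersburg Math. J. 20 (2009).

\bibitem{SY} R. Schoen and S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. 65 (1979).

\bibitem{ST} Y. Shi and L.-F. Tam, \emph{Positive mass theorem and the boundary behaviors of compact manifolds with nonnegative scalar curvature}, J. Differential Geom. 62 (2002).

\bibitem{SWW} Y. Shi, W. Wang, and G. Wei, \emph{Total mean curvature of the boundary and nonnegative scalar curvature fill-ins}, J. Reine Angew. Math. 784 (2022).

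\bibitem{WWXZ} G. Wang, J. Wang, Z. Xie, and B. Zhu, \emph{Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds}, arXiv:2609.15907.

\bibitem{WW} W. Wang and G. Wei, \emph{Diffusion and reaction in the quasi-spherical equation: mean curvature deformations for fill-ins}, arXiv:2609.13999.

\bibitem{WY} Y. Wang, \emph{Fill-ins of tori with scalar curvature bounded from below}, arXiv:2411.14667.

\bibitem{WZ} Z. Wang, \emph{Unbounded total mean curvature with prescribed boundary metric}, arXiv:2611.04762.

\bibitem{Wi} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. 80 (1981).

\end{thebibliography}

\end{document}
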